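# Learning a Chow–Liu Tree on a Large Alphabet

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the selection of a dependence tree for $d$ variables with $m$ values each, when their law factorizes over an unknown tree. We show that, up to logarithmic factors, the number of observations needed to find a tree within $\varepsilon$ of the truth in Kullback–Leibler divergence is
$$\min\left\{ d\,m^{3/2}/\varepsilon,\ (d\,m/\varepsilon)^{4/3}\right\}.$$
The known guarantee for the Chow–Liu algorithm is cubic in $m$, and estimating the law itself has a quadratic cost. Our selector runs in polynomial time. It rests on a significance test that matches observations only on the covariate of the null hypothesis, followed by a matroid intersection step. The same number of observations suffices to test whether two unknown tree models are equal.

## 1. Introduction

Selecting a tree model from data is a basic task in statistics and machine learning. Suppose that $d$ variables take $m$ values each and that their law factorizes over an unknown tree. How many observations are needed to find a tree whose Kullback–Leibler loss is at most $\varepsilon$? Chow and Liu (1968) proposed the maximum spanning tree of the empirical mutual informations. Bhattacharyya et al. (2023) showed that it succeeds with $\tilde O(dm^3/\varepsilon)$ observations, where $\tilde O$ hides logarithmic factors, and Daskalakis and Pan (2021) obtained the optimal rate for binary variables. These results settle the roles of $d$ and $\varepsilon$ but leave open that of $m$. Jiao, Han and Weissman (2016) used better estimators of mutual information, which work with about $m^2/\log m$ observations. Bhattacharyya et al. (2024) estimated the whole law at a cost quadratic in $m$.

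Two routes have been followed, and each meets a barrier. The "scoring" route estimates the mutual informations or the two-way tables, which takes $m^{2-o(1)}$ observations. The "testing" route checks conditional independences among triples of variables, usually under a minimal signal condition, see Gao, Wang and Aragam (2025). A general test of conditional independence needs about $m^{7/4}$ observations, see Canonne et al. (2018) and Seyfried, Sen and Tomamichel (2025).

We determine the sample complexity in $d$, $m$ and $\varepsilon$ jointly, up to log factors. The main idea comes from Lavergne, Maistre and Patilea (2014). To test whether a covariate $X$ is significant given $W$, they compare observations that are close in $W$ only, and let $X$ enter through a weight function. This avoids paying for the joint dimension of $(W,X)$. We apply their principle to discrete data, with a weight function learned from a second sample.

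The resulting procedure has three properties. First, it passes both barriers: the exponent of $m$ is at most $3/2$, it is $4/3$ for fixed $d$ and $\varepsilon$, and our lower bound shows that neither can be improved. To our knowledge, no bound below $m^{2-o(1)}$ was available for this problem. Second, it needs no minimal signal, no lower bound on probabilities, and no tuning parameter other than the confidence level. Third, it runs in polynomial time, although it assigns no score to any edge.

Several other ingredients are borrowed. Learning a direction on one sample and testing it on another follows Lundborg et al. (2024). The normalization of the weights follows Chan et al. (2014) and Diakonikolas and Kane (2016), and calibration by symmetry goes back to Efron (1969). Our determinant argument adapts a classical proof of the basis exchange theorem of Brualdi (1969). The lower bound hides light cells among heavy ones, a device due to Batu et al. (2013).

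Section 2 describes the test and the selector. Section 3 states the upper and lower bounds and their consequences. Section 4 concludes, and Section 5 contains the proofs.

## 2. Framework and Procedure

### 2.1 The Selection Problem

Let $Z=(Z_1,\dots,Z_d)$ have law $P$ on $[m]^d$, where $[m]=\{1,\dots,m\}$. Write $H$ for entropy, $I$ for mutual information, and $I_{uv}=I(Z_u;Z_v)$. Logarithms are natural.

Given a spanning tree $T$ on $[d]$, choose a root. Let $P_T$ be the product of the law of the root and of the conditional law of each other variable given its parent. It does not depend on the root. We say that $P$ factorizes over $T$ if $P=P_T$. Chow and Liu (1968) showed that $P_T$ minimizes $\mathrm{KL}(P\|Q)$ among the laws $Q$ that factorize over $T$, and that
$$\mathrm{KL}(P\|P_T)=\sum_v H(Z_v)-H(Z)-\sum_{uv\in T}I_{uv}.$$
If $P$ factorizes over $T^*$, the loss of a tree $T$ is therefore
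$$L(T):=\mathrm{KL}(P\|P_T)=\sum_{uv\in T^*}I_{uv}-\sum_{uv\in T}I_{uv}.\tag{1}$$

### 2.2 Testing Principle

Consider three variables $Y,W,X$ with values in $[m]$, and the null hypothesis that $X$ is not significant given $W$,
$$H_0:\ Y\perp X\mid W .$$
To select a tree, we only need power against alternatives in which the two covariates exchange their roles,
$$H_1(\eta):\ Y\perp W\mid X\quad\text{and}\quad I(Y;X\mid W)\ge\eta,\qquad 0<\eta\le1 .$$
Let $p_x$ be the law of $Y$ given $X=x$. With the convention $0/0=0$, define
$$\Delta(p,q)=\sum_y\frac{(p(y)-q(y))^2}{p(y)+q(y)}\in[0,2],\qquad \zeta=\frac{\eta}{16\log(4m/\eta)} .$$
The next lemma separates the two hypotheses using pairs that agree on $W$ only.

**Lemma 1.** *Given $W$, let $(Y,X)$ and $(Y',X')$ be independent draws from the conditional law of $(Y,X)$. For a function $\psi$, define*
$$J(\psi)=\mathbb E\left[\psi(X,X',Y)-\psi(X,X',Y')\right].$$
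*(i) Under $H_0$, $J(\psi)=0$ for every $\psi$.*

*(ii) Under $H_1(\eta)$, the choice $\psi(x,x',y)=\dfrac{p_x(y)-p_{x'}(y)}{p_x(y)+p_{x'}(y)}$ gives $J(\psi)=\mathbb E\,\Delta(p_X,p_{X'})\ge\zeta$.*

*Proof.* Under $H_0$, $Y$ and $Y'$ have the same law given $(W,X,X')$, which proves (i). Under $H_1(\eta)$, these laws are $p_X$ and $p_{X'}$, which gives the equality in (ii).

For the inequality, let $Q(y,w,x)=P(w,x)P(y\mid w)$ and $\rho=p_x(y)/P(y\mid w)$. Then $I(Y;X\mid W)=\mathbb E_Q\varphi(\rho)$, where $\varphi(\rho)=\rho\log\rho-\rho+1$. Moreover,
$$\mathbb E_Q\rho^2=\sum_wP(w)\sum_{y}\sum_xP(x\mid y,w)\,p_x(y)\le m .$$
Let $K=(4m/\eta)^2$. For $\rho\le3$, we have $\varphi(\rho)\le(\rho-1)^2$. For $3\le\rho\le K$, we have $\varphi(\rho)\le\rho\log K$ and $\rho(\rho+1)\le3(\rho-1)^2$. For $\rho>K$, we have $\varphi(\rho)\le2\rho^{3/2}\le2\rho^2/\sqrt K$. In all cases,
$$\varphi(\rho)\le4\log K\,\frac{(\rho-1)^2}{\rho+1}+\frac{2\rho^2}{\sqrt K}.$$
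Taking expectations gives $\eta\le4\log K\cdot\mathbb E\,\Delta(p_X,P(\cdot\mid W))+\eta/2$. Since $P(\cdot\mid W)=\mathbb E[p_{X'}\mid W,X]$ and $\Delta$ is convex in its second argument, Jensen's inequality gives the result. ∎

### 2.3 The Test

Split $5n$ observations of $(Y,W,X)$ into a main sample of size $n$ and a reference sample of size $4n$.

Within each value of $W$, pair the main observations in their order of appearance, leaving out at most one. Denote the $i$-th pair by $(Y_i,X_i)$ and $(Y_i',X_i')$. Let $k_x$ be the number of paired observations for which $X=x$.

Call $x$ *available* if $k_x\ge1$ and the reference sample contains at least $2k_x$ observations with $X=x$. In that case, let $\hat p_x$ be the empirical law of $Y$ on the first $k_x$ of them, and $\tilde p_x$ its empirical law on the next $k_x$.

Let $\mathcal I$ be the set of pairs for which $X_i$ and $X_i'$ are distinct and both available. For $i\in\mathcal I$, set $r_i=\min(k_{X_i},k_{X_i'})$ and
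$$\psi_i(y)=\frac{\hat p_{X_i}(y)-\hat p_{X_i'}(y)}{\tilde p_{X_i}(y)+\tilde p_{X_i'}(y)+1/r_i},\qquad t_i=\psi_i(Y_i)-\psi_i(Y_i') .$$
With $S_n=\sum_{i\in\mathcal I}t_i$ and $V_n=(\sum_{i\in\mathcal I}t_i^2)^{1/2}$, the test is
$$\text{reject }H_0\text{ if }S_n>2V_n .\tag{2}$$
At no stage do two observations have to agree on both $W$ and $X$.

### 2.4 The Tree

Given $N$ observations of $Z$ and a level $\delta$, form $k=\lceil8\log(d^3/\delta)\rceil$ disjoint folds of size $5n$, where $n=\lfloor N/(5k)\rfloor$. For each ordered triple of distinct variables, apply (2) on every fold, and reject if more than half of the folds reject.

For $u\ne v$, let $B(u,v)$ consist of $u$, $v$, and every other vertex $a$ such that neither $(Y,W,X)=(Z_u,Z_a,Z_v)$ nor $(Y,W,X)=(Z_v,Z_a,Z_u)$ leads to rejection. These are the vertices that may lie between $u$ and $v$.

For each pair $f=\{a,b\}$ of distinct vertices, let $G_f$ be the graph on $[d]$ that joins $u$ and $v$ whenever $f\not\subset B(u,v)$. Call a collection $(f_1,K_1),\dots,(f_{d-1},K_{d-1})$ *admissible* if

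1. each $K_i$ is a connected component of $G_{f_i}$;
2. $f_1,\dots,f_{d-1}$ form a spanning tree;
3. the indicator vectors $\mathbf 1_{[d]},\mathbf 1_{K_1},\dots,\mathbf 1_{K_{d-1}}$ form a basis of $\mathbb F_2^d$.

The selected tree is $\hat T=\{f_1,\dots,f_{d-1}\}$ for any admissible collection. If there is none, $\hat T$ is arbitrary.

There are fewer than $d^3$ couples $(f,K)$ satisfying the first condition. The second and third conditions ask for $d-1$ of them that are independent in two matroids: a graphic matroid, and a linear matroid in $\mathbb F_2^d$ modulo $\mathbf 1_{[d]}$. A largest common independent set of two such matroids can be found in polynomial time (Edmonds, 1979). Hence $\hat T$ is computable in time polynomial in $d$, $N$ and $\log m$.

## 3. Theoretical Properties

### 3.1 Assumptions

**Assumption 1.** *(i) The observations are independent draws from a law $P$ on $[m]^d$, with $d\ge3$ and $m\ge2$. (ii) $P$ factorizes over some spanning tree $T^*$.*

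Below, $C$ and $c$ denote positive absolute constants, $0<\delta\le1/2$, and
$$\mathcal R(t)=\min\left\{m^{3/2}/t,\ (m/t)^{4/3}\right\},\qquad\Lambda=\log(8dm/\varepsilon).$$

### 3.2 Upper Bounds

We first give the finite-sample behavior of the test.

**Theorem 1.** *Consider independent draws from any law of $(Y,W,X)$ on $[m]^3$.*

*(i) Under $H_0$, test (2) rejects with probability at most $1/8$, for every $n$.*

*(ii) Under $H_1(\eta)$, it rejects with probability at least $3/4$ if $n\ge C\,\mathcal R(\zeta)$.*

The theorem says nothing about triples that satisfy neither hypothesis, and most triples in a tree can be of this kind. The selector succeeds whatever the test returns on them.

**Theorem 2.** *Under Assumption 1, let $0<\varepsilon\le d$ and*
$$N\ge C\log(d/\delta)\,\min\left\{\frac{d\,m^{3/2}\Lambda}{\varepsilon},\ \left(\frac{d\,m\,\Lambda}{\varepsilon}\right)^{4/3}\right\}.\tag{3}$$
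*Then $L(\hat T)\le\varepsilon$ with probability at least $1-\delta$.*

**Corollary 1.** *Under Assumption 1, suppose that $I(Z_u;Z_v\mid Z_a)\ge\eta$ for every edge $uv$ of $T^*$ and every $a\notin\{u,v\}$, where $0<\eta\le1$. If $N\ge C\log(d/\delta)\,\mathcal R(\zeta)$, then $\hat T=T^*$ with probability at least $1-\delta$.*

The Chow–Liu algorithm itself does not satisfy Theorem 2. To see this, take $m$ even and let $Z_1$ be a fair bit. Let $Z_2$ and $Z_3$ each consist of a copy of $Z_1$ flipped with probability $1/4$, together with a uniform symbol from $[m/2]$, all noises being independent. Every tree containing the edge $23$ has a positive loss that does not depend on $m$.

If $N\ge m$, the empirical law $\hat p$ of $Z_2$ satisfies $\mathbb E\sum_z\hat p(z)^2\le2/m$. Its entropy is at least $-\log\sum_z\hat p(z)^2$, hence at least $\log(m/16)$ with probability at least $7/8$. The same holds for $Z_3$, while the empirical joint entropy is at most $\log N$. So for $m\le N<m^2/512$, with probability at least $3/4$, the empirical information between $Z_2$ and $Z_3$ exceeds $\log2$ and the edge $23$ is selected.

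### 3.3 Lower Bound

**Theorem 3.** *Let $d\ge3$, $m\ge4$, $0<\varepsilon\le d/8000$, and*
$$1\le N\le c\,\min\left\{\frac{d\,m^{3/2}}{\varepsilon},\ \left(\frac{d\,m}{\varepsilon}\right)^{4/3}\right\}.$$
*For every selector $\tilde T$, possibly randomized, there is a law satisfying Assumption 1 under which $L(\tilde T)>\varepsilon$ with probability at least $1/4$.*

For any fixed $\delta<1/4$, Theorems 2 and 3 match up to a factor of order $\Lambda^{4/3}\log d$. The two regimes meet at $d/\varepsilon=\sqrt m$.

### 3.4 Estimating and Comparing Tree Models

A tree model has about $dm^2$ parameters. On a large alphabet, the tree can thus be selected from a vanishing fraction of the data used to fit them.

**Corollary 2.** *Root $\hat T$, and estimate each factor of $P_{\hat T}$ by the add-one rule from $N'$ further observations. The resulting law $\hat P$ satisfies $\mathbb E[\mathrm{KL}(P\|\hat P)\mid\hat T]\le L(\hat T)+dm^2/N'$.*

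Let $h^2(P,Q)=\frac12\sum_z(\sqrt{P(z)}-\sqrt{Q(z)})^2$. For testing the equality of two laws that factorize over unknown and possibly different trees, Daskalakis and Pan (2017) obtained a bound proportional to $m^{4.5}$. The next result lowers the exponent to $3/2$, the one they obtained for a common tree.

**Corollary 3.** *Let $P$ and $Q$ satisfy Assumption 1, each with its own tree, and let $0<\varepsilon\le1$. Given $N$ observations from each law, with $N$ as in (3) for a large enough $C$, a polynomial-time test distinguishes $P=Q$ from $h^2(P,Q)\ge\varepsilon$ with error probabilities at most $\delta$.*

## 4. Conclusion

On a large alphabet, selecting a tree model is polynomially cheaper than estimating it, and also cheaper than testing one conditional independence against general alternatives. The reason is that the relevant alternatives have a sufficient covariate of their own, so observations never need to be matched on two covariates at once. We have not determined the exact logarithmic factors or optimized the constants. Our guarantees require the law to factorize exactly over a tree.

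## 5. Proofs

The proofs of Lemmas 2 to 5 are given in the Appendix.

### 5.1 Proof of Theorem 1

**Part (i).** Condition on the reference sample and on all values of $(W,X)$ in the main sample. This fixes the pairs, the set $\mathcal I$ and the functions $\psi_i$. Under $H_0$, the responses are independent, and $Y_i$ and $Y_i'$ have the same law. Hence the $t_i$ are independent and symmetric. Given also the $|t_i|$, the sum $S_n$ is symmetric with variance $V_n^2$. Chebyshev's inequality gives $\mathbb P(S_n>2V_n)\le1/8$.

**Part (ii).** Call the values of $(W,X)$ in both samples the *design*. For $i\in\mathcal I$, define the following functions of $y$:
$$\beta_i=p_{X_i}-p_{X_i'},\qquad\sigma_i=p_{X_i}+p_{X_i'},\qquad\tau_i=\sigma_i+1/r_i,\qquad\omega_i=(\tilde p_{X_i}+\tilde p_{X_i'}+1/r_i)^{-1}.$$
Set
$$A_n=\sum_{i\in\mathcal I}\sum_y\frac{\beta_i^2}{\tau_i},\qquad D_n=\sum_{i\in\mathcal I}\sum_y\frac{\beta_i^2}{\sigma_i},\qquad v_n=\min(n,m^2).$$
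These three quantities depend only on the design. Each $x$ occurs in at most $k_x$ pairs, so
$$\sum_{i\in\mathcal I}\frac1{r_i}\le\sum_{i\in\mathcal I}\left(\frac1{k_{X_i}}+\frac1{k_{X_i'}}\right)\le m.\tag{4}$$
Part (ii) follows from the next two propositions.

**Proposition 1.** *There is an absolute constant $C_1$ such that, under $H_1(\eta)$ and given any design with $A_n\ge C_1\sqrt{v_n}$, the test rejects with probability at least $7/8$.*

*Proof.* All expectations are conditional on the design. Under $H_1(\eta)$, the responses are independent, and a response has law $p_x$ when its covariate $X$ equals $x$. In particular, the $\hat p_x$, the $\tilde p_x$ and the main responses are mutually independent. We use the following bound.

**Lemma 2.** *For all $i\in\mathcal I$ and all $y$, $\mathbb E\,\omega_i(y)^2\le15/\tau_i(y)^2$.*

We first bound $V_n$. Since $\mathbb E(\hat p_{X_i}-\hat p_{X_i'})^2\le\beta_i^2+\sigma_i/r_i$ at each $y$,
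$$\mathbb E\,t_i^2\le2\sum_y\sigma_i\,\mathbb E\,\psi_i^2\le30\sum_y\frac{\beta_i^2}{\tau_i}+30\sum_y\frac{\sigma_i^2}{r_i\tau_i^2}.$$
The last sum is at most $m/r_i$, because $\sigma_i\le\tau_i$. It is also at most $1/2$, because $\tau_i^2\ge4\sigma_i/r_i$ and $\sum_y\sigma_i=2$. By (4),
$$\mathbb E\,V_n^2\le30(A_n+v_n).\tag{5}$$

Next let $e_x=\hat p_x-p_x$, and decompose $S_n=S_{0n}+S_{1n}+S_{2n}$, where
$$S_{0n}=\sum_{i,y}\omega_i\beta_i^2,\qquad S_{1n}=\sum_{i,y}\omega_i\beta_i(e_{X_i}-e_{X_i'}),\qquad S_{2n}=\sum_i\big(t_i-\mathbb E[t_i\mid\text{reference sample}]\big).$$
Given the reference sample, the terms of $S_{2n}$ are independent and centered, so $\mathbb E\,S_{2n}^2\le\mathbb E\,V_n^2$.

We can write $S_{1n}=\sum_x\sum_y g_xe_x$, where $g_x=\sum_{i:X_i=x}\omega_i\beta_i-\sum_{i:X_i'=x}\omega_i\beta_i$ has at most $k_x$ terms. The $e_x$ are centered, independent of each other, and independent of the functions $g_x$. By the Cauchy–Schwarz inequality and Lemma 2,
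$$\mathbb E\,S_{1n}^2\le\sum_x\frac1{k_x}\sum_yp_x\,\mathbb E\,g_x^2\le\sum_{i,y}\sigma_i\beta_i^2\,\mathbb E\,\omega_i^2\le15A_n .$$

Finally, the Cauchy–Schwarz inequality gives
$$A_n^2\le S_{0n}\sum_{i,y}\frac{\beta_i^2}{\tau_i^2\omega_i}.$$
The last sum has expectation $A_n$, because $\mathbb E[1/\omega_i]=\tau_i$.

Apply Markov's inequality at level $1/32$ to this sum and to $V_n^2$, $S_{1n}^2$ and $S_{2n}^2$. With probability at least $7/8$, we get $S_{0n}\ge A_n/32$, while $V_n$, $|S_{1n}|$ and $|S_{2n}|$ are all at most $31\sqrt{A_n+v_n}$. On this event,
$$S_n-2V_n\ge A_n/32-124\sqrt{A_n+v_n}.$$
Since $v_n\ge1$, this is positive when $A_n\ge C_1\sqrt{v_n}$ and $C_1$ is large enough. ∎

**Proposition 2.** *Under $H_1(\eta)$, if $n\ge C\mathcal R(\zeta)$ with $C$ large enough, then $A_n\ge C_1\sqrt{v_n}$ with probability at least $7/8$.*

*Proof.* As $\zeta\le1$, the condition on $n$ implies $n\zeta\ge Cm$. Little is then lost by pairing and by discarding unavailable values.

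**Lemma 3.** *Under $H_1(\eta)$, if $n\zeta\ge Cm$ with $C\ge20$, then $\mathbb P(D_n\ge n\zeta/20)\ge1-208/C$.*

By the Cauchy–Schwarz inequality, the bound $|\beta_i|\le\sigma_i$, and (4),
$$D_n^2\le A_n\sum_{i,y}\frac{\beta_i^2\tau_i}{\sigma_i^2}\le A_n\Big(D_n+\sum_i\frac m{r_i}\Big)\le A_n(D_n+m^2).$$
On the event of Lemma 3, it follows that
$$A_n\ge\min\left\{\frac{n\zeta}{40},\ \frac{n^2\zeta^2}{800\,m^2}\right\}.$$
We have $n\zeta\ge Cm\ge C\sqrt{v_n}$. If $n\ge Cm^{3/2}/\zeta$, then $n^2\zeta^2/m^2\ge C^2m$. If $n\ge C(m/\zeta)^{4/3}$, then $n^2\zeta^2/m^2\ge C^{3/2}\sqrt n$. In both cases $A_n\ge C\sqrt{v_n}/800$. ∎

### 5.2 Proofs of Theorem 2 and Corollary 1

We use the global Markov property: if a set of vertices separates two others in $T^*$, the corresponding variables are conditionally independent. It holds for every law that factorizes over $T^*$, without positivity (Lauritzen, 1996).

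For $0<\eta\le1$, consider two properties of the sets $B(u,v)$.

- **(A)** For all $u\ne v$, $B(u,v)$ contains the path from $u$ to $v$ in $T^*$.
- **(B)** For every edge $uv$ of $T^*$ and every $a\in B(u,v)$, $I(Z_u;Z_v\mid Z_a)<\eta$.

**Proposition 3.** *If $N\ge C\log(d/\delta)\mathcal R(\zeta)$, then (A) and (B) hold with probability at least $1-\delta$.*

*Proof.* Take an ordered triple that satisfies $H_0$ or $H_1(\eta)$. By Theorem 1 and Hoeffding's inequality, the majority vote errs on it with probability at most $e^{-k/8}\le\delta/d^3$. With probability at least $1-\delta$, no such vote errs. We work on this event.

If $a$ is interior to the path from $u$ to $v$, both triples used to define $B(u,v)$ satisfy $H_0$. This gives (A).

Now let $uv\in T^*$ and $I(Z_u;Z_v\mid Z_a)\ge\eta$, so that $a\notin\{u,v\}$. Exchanging $u$ and $v$ if needed, assume that $u$ separates $a$ from $v$. Then $(Y,W,X)=(Z_v,Z_a,Z_u)$ satisfies $H_1(\eta)$, so $a\notin B(u,v)$. This gives (B). ∎

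**Proposition 4.** *(i) Under (A), an admissible collection exists.*

*(ii) For any admissible collection, the edges of $T^*$ can be listed as $u_1v_1,\dots,u_{d-1}v_{d-1}$ in such a way that $f_i\subset B(u_i,v_i)$ for all $i$.*

*Proof.* Define $\partial:\mathbb F_2^d\to\mathbb F_2^{T^*}$ by $(\partial z)_{uv}=z_u+z_v$. Since $T^*$ is connected, the kernel of $\partial$ is spanned by $\mathbf 1_{[d]}$. The third condition of admissibility is thus equivalent to
$$\det(\partial\mathbf 1_{K_1},\dots,\partial\mathbf 1_{K_{d-1}})\ne0.\tag{6}$$

(i) Let $f_1,\dots,f_{d-1}$ be the edges of $T^*$. Let $F_i$ be one of the two parts obtained by deleting $f_i$ from $T^*$. If $u\in F_i$ and $v\notin F_i$, the path from $u$ to $v$ contains $f_i$. By (A), $u$ and $v$ are then not adjacent in $G_{f_i}$. Hence $F_i$ is a union of components of $G_{f_i}$.

The vectors $\partial\mathbf 1_{F_i}$ form the canonical basis, so their determinant is nonzero. Write each $\mathbf 1_{F_i}$ as the sum of the indicators of its components and expand by multilinearity. Some choice of components $K_i\subset F_i$ must satisfy (6).

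(ii) By (6), some term in the permutation expansion of the determinant is nonzero. This term lists the edges of $T^*$ so that exactly one of $u_i$ and $v_i$ lies in $K_i$. As $K_i$ is a component of $G_{f_i}$, the vertices $u_i$ and $v_i$ are not adjacent in $G_{f_i}$. By definition, this means $f_i\subset B(u_i,v_i)$. ∎

It remains to compare the informations of matched edges.

**Lemma 4.** *For every edge $uv$ of $T^*$ and all distinct vertices $a$ and $b$,*
$$I_{uv}-I_{ab}\le I(Z_u;Z_v\mid Z_a)+I(Z_u;Z_v\mid Z_b).$$

By (1), Proposition 4(ii) and Lemma 4,
$$\text{under (B), the tree }T\text{ of any admissible collection has }L(T)\le2d\eta.\tag{7}$$
Take $\eta=\varepsilon/(2d)$, so that $\zeta=\varepsilon/(32d\Lambda)$. Theorem 2 then follows from Proposition 3, Proposition 4(i) and (7).

Under the condition of Corollary 1, (B) forces $B(u,v)=\{u,v\}$ for each edge $uv$ of $T^*$. Proposition 4 then gives $\hat T=T^*$. ∎

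### 5.3 Proof of Theorem 3

Set
$$\eta=\frac{120\,\varepsilon}d\le\frac1{66},\qquad g=\lfloor m/4\rfloor,\qquad M=g^2\ge\frac{m^2}{64},\qquad\alpha=\min\Big(\frac1{32},\frac NM\Big),\qquad\lambda=\frac{66\,\eta N}M .$$
By assumption $N\le c'\mathcal R(\eta)$, where $c'=120^{4/3}c$ can be taken as small as we wish. In particular, we may assume $\lambda\le1$.

**A random law for three variables.** Each cell of $[g]^2$ is independently declared *heavy* with probability $\alpha$, and *light* otherwise. A heavy cell has weight $1$ and coefficient $\theta=0$. A light cell has weight $\lambda$, and its coefficient $\theta$ is an independent uniform sign. One extra cell $(1,g+1)$ has weight $16N$ and coefficient $0$. Let $b$ be another independent uniform sign.

Given these parameters, draw a cell $(G,J)$ with probability proportional to its weight. Independently, draw three independent uniform signs $\xi,\xi_+,\xi_-$. Then draw a sign $S$ with conditional mean $\theta_{GJ}\,\xi_b$. The three variables are
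$$U_+=(\xi,G,\xi_+),\qquad U_-=(\xi,G,\xi_-),\qquad Y=(J,S).$$
Each takes at most $4g\le m$ values. Their law factorizes over the path that joins $U_b$ to both $U_{-b}$ and $Y$.

Let $\pi$ be the probability that $(G,J)$ is light. Then
$$I(U_+;U_-)=\log2+H(G),\qquad I(U_b;Y)=I(G;J)+\pi\log2,\qquad I(U_{-b};Y)=I(G;J).$$
Since $H(G)\ge I(G;J)$, every other forest on these three vertices has total information smaller than that of the true path by at least $\pi\log2$.

Call the parameters *regular* if at most $\min(M/2,16N)=16\alpha M$ cells are heavy. By Markov's inequality, this has probability at least $15/16$. For regular parameters, the light cells have total weight at least $\lambda M/2=33\eta N$. The total weight of all cells is at most $32N+\lambda M\le33N$. Hence $\pi\ge\eta$.

**Lemma 5.** *For $c'$ small enough, the laws of $N$ observations given $b=+$ and given $b=-$, averaged over the other parameters, are within total variation distance $1/4$.*

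**From three variables to $d$.** Take $q=\lfloor d/3\rfloor\ge d/5$ independent triples with independent parameters, and let the remaining variables be constant. The resulting law satisfies Assumption 1, and edges that do not lie within a triple carry no information.

From $\tilde T$, guess $b=+$ for a triple if $\tilde T$ contains both edges of the corresponding path, and guess $b=-$ otherwise. The data from the other triples are independent of the sign and the data of this triple. By Lemma 5, each guess is therefore wrong with probability at least $3/8$.

Let $F$ be the fraction of triples that have regular parameters and a wrong guess. Then $\mathbb EF\ge3/8-1/16=5/16$, so $\mathbb P(F>1/16)\ge1/4$. On this event, (1) gives
$$L(\tilde T)\ge Fq\,\eta\log2>\frac d{80}\cdot\frac{120\,\varepsilon}d\,\log2>\varepsilon .$$
The probability bound holds on average over the parameters, hence for at least one of their values. ∎

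### 5.4 Proofs of Corollaries 2 and 3

**Corollary 2.** From $j$ draws of a law $p$ on $[m]$ with counts $n_y$, the add-one rule gives $\hat p(y)=(n_y+1)/(j+m)$. Since $\mathbb E[1/(n_y+1)]\le1/((j+1)p(y))$, Jensen's inequality yields
$$\mathbb E\,\mathrm{KL}(p\|\hat p)\le\log\frac{j+m}{j+1}\le\frac m{j+1}.$$
Apply this for each value $w$ of a parent, where $j$ is binomial with parameters $N'$ and $P(w)$. Weighting by $P(w)$ and using the same binomial bound, each factor contributes at most $m^2/(N'+1)$. By the chain rule, $\mathbb E[\mathrm{KL}(P\|\hat P)\mid\hat T]$ equals $L(\hat T)$ plus the $d$ contributions. ∎

**Corollary 3.** We use two published results.

- If two laws factorize over the same rooted tree, their $h^2$ is at most the sum of the $h^2$ between their root marginals and between their edge marginals (Daskalakis and Pan, 2017).
- For two unknown laws on $m^2$ points, equality can be tested against $h^2\ge t$ in polynomial time, with error probabilities at most $1/3$, from $C\mathcal R(t)$ observations (Daskalakis, Kamath and Wright, 2018).

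On half of the data, compute the sets $B(u,v)$ for each law at level $\delta/4$, and intersect them. Reject if the intersections have no admissible collection. Otherwise, let $T$ be the tree of one such collection. On the other half, test the equality of the marginals of $P$ and $Q$ on each edge of $T$, with $t=\varepsilon/(4d)$ and a majority vote over $C\log(d/\delta)$ repetitions. Reject if any edge is rejected.

With probability at least $1-\delta$, (A) and (B) hold for both laws with $\eta=\varepsilon/(16d)$, and no edge test errs. We work on this event.

If $P=Q$, the same $T^*$ can be used for both laws, and the intersections satisfy (A). An admissible collection then exists, and the test accepts.

Suppose now that $h^2(P,Q)\ge\varepsilon$ and that an admissible collection exists. The intersections satisfy (B) for each law, so (7) shows that $T$ has loss at most $\varepsilon/8$ under each. Since $h^2\le\mathrm{KL}/2$, both $h(P,P_T)$ and $h(Q,Q_T)$ are at most $\sqrt\varepsilon/4$. Hence $h^2(P_T,Q_T)\ge\varepsilon/4$. The laws $P_T$ and $Q_T$ have the same marginals as $P$ and $Q$ on the edges of $T$, and the root term is at most the term of an incident edge. Some edge therefore has $h^2\ge\varepsilon/(4d)$, and the test rejects. ∎

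## Appendix

**Proof of Lemma 2.** Fix $i$ and $y$. We always have $\omega_i\le r_i$, which settles the case $\sigma_i=0$. Otherwise, choose $x\in\{X_i,X_i'\}$ with $p:=p_x(y)\ge\sigma_i/2$. The count $R=k_x\tilde p_x(y)$ is binomial with parameters $k_x$ and $p$. Since $r_i\le k_x$, we have $\omega_i\le k_x/(R+1)$. Therefore
$$\mathbb E\,\omega_i^2\le\mathbb E\frac{2k_x^2}{(R+1)(R+2)}\le\frac{2k_x^2}{(k_x+1)(k_x+2)p^2}\le\frac8{\sigma_i^2}.$$
Combining the two bounds gives $(\sigma_i+1/r_i)(\mathbb E\,\omega_i^2)^{1/2}\le\sqrt8+1<\sqrt{15}$. ∎

**Proof of Lemma 3.** With the notation of Lemma 1, let $D(w)=\mathbb E[\Delta(p_X,p_{X'})\mid W=w]\in[0,2]$. Let $U$ be the sum of $D(W)$ over the main sample. By Lemma 1, $\mathbb EU\ge n\zeta$, and $\operatorname{Var}U\le2\,\mathbb EU$. Chebyshev's inequality gives $U\ge n\zeta/2$, except with probability at most $8/C$.

Let $D_n'$ be the sum of $\Delta(p_{X_i},p_{X_i'})$ over all pairs. Given the values of $W$, its terms are independent and lie in $[0,2]$. At most one observation is unpaired for each value of $W$. So when $U\ge n\zeta/2$, the conditional mean $\mu$ of $D_n'$ satisfies $\mu\ge U/2-m\ge n\zeta/5$. Its conditional variance is at most $2\mu$. Hence $D_n'\ge n\zeta/10$, except with a further probability at most $40/C$.

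Pairs with $X_i=X_i'$ contribute nothing to $D_n'$. It remains to count the pairs with an unavailable value. Let $n_x$ and $n_x'$ be the numbers of main and reference observations with $X=x$. Since $k_x\le n_x$, the number of such pairs is at most
$$\sum_xk_x\,\mathbf 1\{n_x'<2k_x\}\le\sum_x(3n_x-n_x')_+ .$$
Put $a=nP(X=x)$ and assume $a>0$. The variable $3n_x-n_x'$ has mean $-a$ and variance at most $13a$. The inequality $z_+\le(z+a)^2/(4a)$ shows that each term on the right has expectation at most $13/4$. Thus $\mathbb E(D_n'-D_n)\le8m$. By Markov's inequality, $D_n'-D_n\le n\zeta/20$, except with probability at most $160/C$. ∎

**Proof of Lemma 4.** The claim is symmetric in $u$ and $v$. We may therefore assume that $a=u$ or that $u$ separates $a$ from $v$. Then $Z_a\perp Z_v\mid Z_u$, and the chain rule gives
$$I_{uv}-I_{av}=I(Z_u;Z_v\mid Z_a).$$
We also have $Z_a\perp Z_v\mid(Z_u,Z_b)$, wherever $b$ lies. Hence
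$$I_{av}-I_{ab}\le I(Z_a;Z_v\mid Z_b)\le I(Z_a,Z_u;Z_v\mid Z_b)=I(Z_u;Z_v\mid Z_b).$$
Adding the two displays proves the claim. ∎

**Proof of Lemma 5.** First suppose that each cell independently yields a Poisson number of observations, with mean equal to its weight. The extra cell and the signs $\xi$ have the same law for both values of $b$, and can be ignored. After averaging over the parameters other than $b$, the $M$ remaining cells are independent with common law
$$Q_b=\alpha\,Q^{\rm heavy}+(1-\alpha)\,Q_b^{\rm light}.$$
An outcome for one cell consists of a count $j$ and a sequence of $j$ marks $(\xi_+,\xi_-,S)$.

The law $Q^{\rm heavy}$ gives each sequence of length $j$ the probability $e^{-1}8^{-j}/j!$. For $j\ge1$, the law $Q_b^{\rm light}$ spreads the mass $e^{-\lambda}\lambda^j/j!$ uniformly over the $2\cdot4^j$ sequences along which $S\xi_b$ is constant. For $j=1$ these are all the sequences, so $Q_+$ and $Q_-$ agree on $j\le1$. Using $\lambda\le1$, we obtain
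$$\sum\left(\sqrt{Q_+}-\sqrt{Q_-}\right)^2\le\sum_{j\ge2}\ \sum_{\text{marks}}\frac{(Q_+^{\rm light})^2+(Q_-^{\rm light})^2}{2\alpha\,Q^{\rm heavy}}\le\frac e{2\alpha}\sum_{j\ge2}\frac{(2\lambda^2)^j}{j!}\le\frac{e^3\lambda^4}\alpha .$$
The left side is subadditive over independent cells, and it bounds the squared total variation distance. The squared distance between the two Poisson experiments is therefore at most
$$\frac{e^3M\lambda^4}\alpha=e^3\,66^4\max\left\{\frac{32\,\eta^4N^4}{M^3},\ \frac{\eta^4N^3}{M^2}\right\}.$$
Since $M\ge m^2/64$ and $N\le c'\min\{m^{3/2}/\eta,(m/\eta)^{4/3}\}$, this is at most $1/100$ for $c'$ small enough.

Now arrange all the Poisson observations in random order and keep the first $N$. Given the parameters, and given that at least $N$ observations exist, these are independent draws from the law of the triple. The extra cell alone has mean count $16N$. By Chebyshev's inequality, there are fewer than $N$ observations with probability at most $16/225$. The distance between the two laws of $N$ observations is thus at most $1/10+32/225<1/4$. ∎
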